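\documentclass[10pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{indentfirst,amsmath,amssymb,amsthm,mathrsfs,enumitem,slashed}
\usepackage[hidelinks]{hyperref}

\newcommand{\step}{\vskip 3mm}
\newcommand{\p}{\partial}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\epsilon}
\newcommand{\scri}{\mathscr{I}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\Cs}{\mathcal{C}}
\newcommand{\Lie}{\mathcal{L}}
\newcommand{\mom}{\mathfrak{m}}
\newcommand{\Mom}{\mathfrak{M}}
\newcommand{\sg}{\slashed{g}}
\newcommand{\jap}[1]{\langle #1\rangle}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}

\newtheorem{theorem}{Theorem}
\newtheorem{definition}{Definition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\title{A classification of vacuum initial data\\ with smooth null infinity}
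\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine which asymptotically Schwarzschild initial data for the vacuum
Einstein equations develop, near spacelike infinity, a smooth past and future
null infinity in the sense of Penrose. We assume symbol bounds, but no symmetry
and no asymptotic expansion. Smoothness forces the data, on a suitable slice, to
have a full expansion in integer powers of $1/r$ and $\log r$. Up to Schwartz
terms and gauge, such data are in bijection with an explicit space of moments,
the same space as in linearized gravity about Minkowski spacetime. Every sequence
of moments is realized by a causally geodesically complete spacetime. As a
corollary, smoothness at past and future null infinity does not force the data to
be asymptotically stationary: there are such spacetimes whose Bondi news decays
only like $|u|^{-4}$ towards spacelike infinity. As a further corollary,
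smoothness forces the news to decay faster than $|u|^{-s}$ for every $s<3$.
\end{abstract}

\tableofcontents

\section{Introduction}

Consider vacuum initial data $d=(\gamma,k)$ on the complement of a ball in $\R^3$,
that is, a metric and a second fundamental form that solve the constraint
equations. Write $x=r\omega$ with $\omega\in S^2$, and let $\sg$ be the round
metric. Fix a mass $m>0$ and let
\[
g_m=-f\,dt^2+f^{-1}dr^2+r^2\sg \qquad\qquad f=1-\tfrac{2m}{r}
\]
be the Schwarzschild metric, with initial data $(\gamma_m,0)$. We call $d$
\emph{admissible} if
\begin{equation}\label{eq:admissible}
\gamma-\gamma_m\in S^{-a}\qquad\qquad k\in S^{-a-1}
\end{equation}
for some $a>1$. Here $S^s$ is the space of symbols, given by all tensors whose
Cartesian components satisfy $\p^\alpha F=O(r^{s-|\alpha|})$ for all $\alpha$. We
call $d$ \emph{polyhomogeneous} if in addition it has a full asymptotic expansion
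in terms $r^{-j}(\log r)^iF_{ji}(\omega)$ with integers $i,j\ge0$.

\begin{definition}\label{def:smooth}
The data have smooth future null infinity if an open subset of their maximal
development $g$ is the interior of a manifold with boundary $\scri^+$ and boundary
defining function $\Omega$, such that:
\begin{itemize}
\item $\Omega^2g$ extends to $\scri^+$ as a smooth Lorentzian metric.
\item For some $R$, every future inextendible null geodesic that stays in the
future domain of dependence of $\{r\ge R\}$ has an endpoint on $\scri^+$.
\end{itemize}
Smooth past null infinity $\scri^-$ is defined by time reflection. The data have
smooth null infinity if they have both.
\end{definition}

This is Penrose's condition \cite{Penrose}, localized near spacelike infinity. It
asks for no uniformity as one approaches spacelike infinity along $\scri^\pm$. To
characterize this condition in terms of initial data is a long standing problem,
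see Friedrich \cite{F04,F18}. We solve it for admissible data. Informally:
\begin{enumerate}[label=(\roman*)]
\item\label{item:exp}
Smoothness forces an expansion: Data with smooth null infinity are polyhomogeneous,
after a decaying change of the slice and of its coordinates.
\item\label{item:free}
There are no nonlinear obstructions: The expansions that occur have the same free
parameters as in linearized gravity about Minkowski spacetime.
\item\label{item:rad}
Smoothness allows radiation at all early times: The free parameters include
outgoing and incoming waves with power law tails.
\end{enumerate}

Stationary spacetimes have smooth null infinity \cite{DS,Dain}. Radiating examples
were obtained in \cite{CD,Corvino}, by gluing data to a stationary end and applying
Friedrich's hyperboloidal stability theorem \cite{F86}. N\"utzi \cite{N2} showed
that small data which are Kerr up to Schwartz terms also have smooth null infinity,
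and constructed such data \cite{N3} using the right inverse of the linearized
constraint operator from \cite{N1}. All these examples are stationary to infinite
order at spacelike infinity.

Necessary conditions have been sought using Friedrich's cylinder at spacelike
infinity \cite{F98}, see \cite{VK1,VK2,VK3,Paetz}. This work concerns smoothness at
the sets where the cylinder meets $\scri^\pm$, for solutions with an expansion in
pure powers along the cylinder. It led Valiente Kroon to ask whether smooth null
infinity allows any radiation near spacelike infinity \cite{VK1}, and to the
conjecture that smoothness of $\scri^+$ and $\scri^-$ forces the data to be
stationary near infinity, see \cite{JVG}. By \ref{item:rad} this fails for admissible
data, even if stationarity is only required to infinite order. Our data may contain
logarithms, and we make no claim about the subclass of data with pure power
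expansions.

Hintz and Vasy \cite{HV} showed that small admissible data have conormal
developments, and that polyhomogeneous data have polyhomogeneous developments. Their
theorem is the analytic starting point of this paper. Christodoulou \cite{Chr},
Kehrberger \cite{Keh} and Kadar and Kehrberger \cite{KK} studied how the behavior of
a solution in the far past produces logarithms at $\scri^+$. We use that mechanism
in reverse, choosing the incoming radiation so that all logarithms cancel.
\step
To state the theorem we need two definitions. The development $g$ of admissible data
has coordinates $(t,x)$ in which $g-g_m$ is a symbol of order less than $-1$ on every
cone $|t|\le cr$ with $c<1$, see Lemma \ref{lem:HV}. We call two data sets
\emph{equivalent} if their developments $g,g'$ satisfy
\begin{equation}\label{eq:equiv}
\Phi^*g-g'\in S^{-\infty}
\qquad\text{for some map $\Phi\in \mathrm{id}+S^{-\eps}$ with $\eps>0$}
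\end{equation}
on every such cone. Thus equivalent data differ by a decaying change of slice and
coordinates, and by Schwartz terms.

Let $(u,r,\omega)$ be the Bondi coordinates at $\scri^+$ from Lemma \ref{lem:bondi},
and let $\Psi_2$ be the middle Newman-Penrose component of the Weyl tensor, relative
to the spheres of constant $u,r$. Expand it first in $1/r$ and then as $u\to-\infty$.
We will obtain
\begin{equation}\label{eq:psi2exp}
\Psi_2\;\sim\;-\frac{m}{r^3}+\sum_{j\ge2}\sum_{n}
r^{-n}|u|^{n-j-2}\,\psi_{j,n}(\omega,\log|u|)
\end{equation}
where each $\psi_{j,n}$ is polynomial in $\log|u|$. Let $\Mom_j$ be the space of pairs
$(A,B)$ of smooth complex functions on $S^2$ whose spherical harmonic modes $\ell$
satisfy
\[
\ell\ge\min\{2,j-1\}\ \text{ for $A$}\qquad\qquad 2\le\ell\le j-2\ \text{ for $B$}
\]
The $j$th \emph{moment} $(A_j,B_j)$ is the projection of
$(\psi_{j,j+2}(\omega,0),\psi_{j,3}(\omega,0))$ onto $\Mom_j$. Set
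$\Mom=\prod_{j\ge2}\Mom_j$, with no growth condition in $j$. In linearized gravity,
the mode $\ell=j-1$ of $A_j$ is a stationary multipole, its higher modes are multipoles
that are polynomial in time, its lower modes are incoming waves, and $B_j$ describes
outgoing waves.

\begin{theorem}\label{thm:main}
Fix $m>0$. There exist polyhomogeneous vacuum data $d_{\mom}$ on $\R^3$, one for every
$\mom\in\Mom$, with the following properties:
\begin{enumerate}[label=(a\arabic*)]
\item\label{item:existence}
Existence: The development of $d_{\mom}$ is causally geodesically complete and has
smooth null infinity, with $\scri^\pm\simeq\R\times S^2$ covering all retarded and
advanced Bondi times. It satisfies \eqref{eq:psi2exp} with moments $\mom$.
\item\label{item:classification}
Classification: Admissible data have smooth null infinity if and only if they are
equivalent to $d_{\mom}$ for some $\mom\in\Mom$.
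\item\label{item:uniqueness}
Uniqueness: Admissible data that are equivalent to $d_{\mom}$ satisfy
\eqref{eq:psi2exp} with moments $\mom$. In particular $\mom$ is unique.
\end{enumerate}
\end{theorem}
This is proved in Section \ref{sec:proof}, as are the two corollaries below. The
expansion of $d_{\mom}$ is constructed recursively, and its terms up to order $r^{-j}$
depend only on the moments up to index $j$. The theorem does not cover data whose
$1/r$ term differs from that of Schwarzschild.
\step
The Bondi news is $\p_uq_1$, where $q_1$ is the coefficient of $1/r$ in the rescaled
angular metric $q$ in \eqref{eq:bondi}.

\begin{corollary}\label{cor:radiating}
There exist admissible data on $\R^3$ whose development $g$ is causally geodesically
complete and has smooth $\scri^\pm\simeq\R\times S^2$, and for which
\[
\p_uq_1=|u|^{-4}N(\omega)+o(|u|^{-4})\quad\text{as $u\to-\infty$}\qquad\text{with $N\neq0$}
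\]
These data are not stationary to infinite order: There is no vector field
$T\in\p_t+S^{-\eps}$ with $\eps>0$ and $\Lie_Tg\in S^{-\infty}$ on a cone $|t|\le cr$.
\end{corollary}

\begin{corollary}\label{cor:news}
If admissible data have smooth null infinity, then their news has a full expansion in
integer powers of $|u|$ and $\log|u|$ as $u\to-\infty$, and it is $O(|u|^{-3+\eps})$ for
every $\eps>0$.
\end{corollary}

{\bf Proof strategy.}
The proof has two parts. For existence, we expand the Bondi metric at spacelike
infinity. The first logarithm at $\scri^+$ is a purely incoming linear wave. We cancel
it by adding to the data an incoming wave with one more logarithm of advanced time,
which does not affect smoothness at $\scri^-$. Hence the obstructions at $\scri^+$ and
$\scri^-$ can be removed independently, at every order (Section \ref{sec:construction}).
The resulting series is realized using the right inverse from \cite{N1}
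(Appendix \ref{ap:constraints}).

For the classification, we first show that smoothness at $\scri^\pm$ is automatically
uniform towards spacelike infinity (Section \ref{sec:uniform}). To leading order, the
difference of two smooth solutions then solves a boundary value problem for the wave
equation, with a regularity condition at each of $\scri^+$ and $\scri^-$. Although the
equation is hyperbolic, after a Mellin transform this problem has an explicit inverse,
with poles only at the integers (Section \ref{sec:scalar}). Hence two smooth solutions
can first differ only at an integer order $j$, and only by an element of $\Mom_j$
(Section \ref{sec:comparison}).

\section{Preliminaries}

\subsection{Function spaces}\label{sec:spaces}

Let $\eta$ be the Minkowski metric on $D=\{|t|<r\}$. Set $y=(t,x)$, $\tau=t/r$ and
$Z=y^\mu\p_\mu$. The operators $Z$ and $\Box=\Box_\eta$ act on Cartesian components, and
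a tensor lies in a function space if its Cartesian components do. Symbol estimates are
understood on every cone $|\tau|\le c<1$, for large $r$.

Near $\scri^+$ we use coordinates $(u,r,\omega)$ with $u=t-r$, and we set
\[
\rho=1/|u|\qquad z=|u|/r=1-\tau\qquad \theta=r\p_r\qquad \lambda=-\log r
\]
Here $\p_r$ is taken at fixed $u$. In terms of $(\rho,z)$ one has $1/r=\rho z$ and
$\theta=-z\p_z$ and $Z=-\rho\p_\rho$. The following estimates are understood on
$\{z\le c\}$ for every $c<2$, for sufficiently small $\rho$.
\begin{itemize}
\item $\A^{a,b}$ is the space of functions that are $O(\rho^az^b)$, together with all
derivatives along $\rho\p_\rho$, $z\p_z$ and rotations.
\item $\Cs^a$ is the space of functions that are $O(\rho^a)$, together with all
derivatives along $\rho\p_\rho$, $\p_z$ and rotations. They are smooth up to $z=0$.
\end{itemize}
One has $\Cs^a=\bigcap_b(\Cs^a+\A^{a,b})$. Cartesian derivatives map
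$z^n\Cs^a\to z^n\Cs^{a+1}$. If $s<a$ then $Z+s$ is invertible on $z^n\Cs^a$, by
integration from $\rho=0$.

A function on $D$ has \emph{order $j$} if it is $r^{-j}$ times a polynomial in $\log r$
with coefficients smooth in $(\tau,\omega)$. On such functions $Z+s$ is invertible for
$s\neq j$. A function is polyhomogeneous if it has a joint expansion at $\rho=0$ and
$z=0$, in integer powers of $\rho,z$ and their logarithms. It is then an asymptotic sum
of terms of integer orders $j$, and each term has an expansion at $\scri^+$ of the form
\begin{equation}\label{eq:series}
\textstyle\sum_{n\ge n_0}r^{-n}|u|^{n-j}\,c_n(\omega,\log|u|,\lambda)
\end{equation}
with $c_n$ polynomial in the last two arguments. The operator $\p_\lambda$ is a derivation
on such series that commutes with coordinate derivatives. A term is \emph{regular at
$\scri^+$} if it has an expansion \eqref{eq:series} that does not depend on $\lambda$.
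Beware that powers of $\log|u|$ are allowed.

The corresponding notions at $\scri^-$ are defined by time reflection. We write $\Cs^a(D)$
for the functions that are in $\Cs^a$ at both $\scri^+$ and $\scri^-$. In Friedrich's
coordinates $\varrho=r/(r^2-t^2)$ and $\tau\in[-1,1]$, this means that all derivatives along
$\varrho\p_\varrho$, $\p_\tau$ and rotations are $O(\varrho^a)$.

\subsection{Scalar waves}\label{sec:scalar}

For a complex number $\sigma$ and a function $\psi(\tau,\omega)$ one computes
\begin{equation}\label{eq:N}
\begin{aligned}
\Box(r^{-1}\varrho^{\sigma-1}\psi)&=r^{-3}\varrho^{\sigma-1}N(\sigma)\psi\\
N(\sigma)&=(\tau^2-1)\p_\tau^2+2(2-\sigma)\tau\p_\tau+(\sigma-1)(\sigma-2)+\Delta_{S^2}
\end{aligned}
\end{equation}
In particular $\Box$ maps $r^{-1}\Cs^a\to r^{-3}\Cs^a$. Let $\re\sigma>1$. In mode $\ell$
the equation $N(\sigma)\psi=0$ is hypergeometric. It has the solutions
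\begin{equation}\label{eq:twosol}
(1-\tau)^{\sigma-1}J(\tau)\qquad\qquad(1+\tau)^{\sigma-1}J(-\tau)
\end{equation}
where, with $P_\ell$ the Legendre polynomial, $J=J_{\ell,\sigma}$ is the polynomial
\[
J(\tau)={}_2F_1\big({-\ell},\ell+1;\sigma;\tfrac{1-\tau}{2}\big)
=(\sigma-1)\int_0^1(1-s)^{\sigma-2}P_\ell\big(1-(1-\tau)s\big)\,ds
\]
The integral shows that every $C^n[-1,1]$-norm of $J$ is bounded by a polynomial in $\ell$
and $|\sigma|$, when $\re\sigma$ is in a compact subset of $(1,\infty)$. One has
\begin{equation}\label{eq:Jends}
J(1)=1\qquad\qquad J(-1)=\prod_{i=0}^{\ell-1}\frac{\sigma-2-i}{\sigma+i}
\end{equation}
where the second identity is the Chu-Vandermonde formula.

Let $\Pi_\ell$ be the projection onto mode $\ell$. For an integer $j\ge2$ and a polynomial
$c=\sum_i\lambda^ic_i$ with $c_i\in C^\infty(S^2)$, define the incoming wave
\[
I_j[c]=\sum_i\p_\sigma^i\Big|_{\sigma=j}\Big(\frac1r\Big(\frac{r+t}{2}\Big)^{1-\sigma}
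\sum_\ell J_{\ell,\sigma}(\tau)\,\Pi_\ell c_i\Big)
\]

\begin{lemma}\label{lem:incoming}
$I_j[c]$ solves $\Box\phi=0$, has order $j$, and is regular at $\scri^-$. Its expansion at
$\scri^+$ starts with $r^{-j}c$. Every series \eqref{eq:series} that solves $\Box\phi=0$
and has no $r^{-1}$ term is the expansion of $I_j[c]$ for a unique $c$. In particular
$\p_\lambda I_j[c]=I_j[\p_\lambda c]$ at $\scri^+$.
\end{lemma}
\begin{proof}
The sum over $\ell$ converges in $C^\infty([-1,1]\times S^2)$, holomorphically in $\sigma$.
The only logarithm in $I_j[c]$ is $\log(r+t)$. Hence the first two statements follow from
\eqref{eq:N}, \eqref{eq:twosol}, \eqref{eq:Jends}. Now let $r^{-n}\phi_n$ be the first
nonzero term of a series solution. Since
\[
\Box=-2r^{-1}\p_u(\theta+1)+r^{-2}(\theta^2+\theta+\Delta_{S^2})
\]
we have $(n-1+\p_\lambda)\p_u\phi_n=0$. If $n\neq1$ then $\p_u\phi_n=0$, which forces $n=j$
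and $\phi_n=c(\omega,\lambda)$. The same argument shows that the difference between the
series and $I_j[c]$ has no first nonzero term.
\end{proof}

\begin{lemma}\label{lem:regular}
Let $j\ge2$. Every solution of $\Box\phi=0$ of order $j$ that is regular at $\scri^+$ and
$\scri^-$ is homogeneous. Let $A$ and $B$ be its coefficients of $r^{-j}$ and of
$r^{-1}|u|^{1-j}$ at $\scri^+$. Then $\phi\mapsto(A,B)$ is a bijection onto the pairs of
smooth functions for which $B$ has only modes $\ell\le j-2$. We write $\phi=\phi_j[A,B]$.
\end{lemma}
\begin{proof}
In mode $\ell$, and in coordinates $(t,r)$, the general solution is
\[
r^\ell(r^{-1}\p_r)^\ell\,\frac{F_{\rm out}(r-t)+F_{\rm in}(r+t)}{r}
\]
The two profiles are unique up to polynomials. Hence for a solution of order $j$ each can
be taken of the form $s^{\ell+1-j}$ times a polynomial in $\log s$. The outgoing part is
regular at $\scri^+$. The incoming part is regular there only if $F_{\rm in}$ has no
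logarithm, since the top power of $\log(r+t)$ multiplies a nonzero rational function.
Likewise $F_{\rm out}$ has no logarithm. Thus $\phi$ is homogeneous.

By Lemma \ref{lem:incoming} the incoming part is of the form $I_j[A]$, and so is the outgoing
part if $\ell\ge j-1$, because then $F_{\rm out}^{(\ell)}=0$. If $\ell\le j-2$ then a nonzero
outgoing part has a nonzero $r^{-1}$ term and no $r^{-j}$ term. This gives injectivity. For
surjectivity, add finitely many outgoing waves to $I_j[A]$.
\end{proof}

The next lemma is the reason for \ref{item:exp}. The use of the Mellin transform is standard
in b-analysis \cite{Melrose}. The point is that $N(\sigma)$ is invertible on smooth functions,
even though it is a hyperbolic operator.

\begin{lemma}\label{lem:mellin}
Let $1<s<s'<s''$ with $s'\notin\Z$. If $\phi\in r^{-1}\Cs^{s-1}(D)$ and
$\Box\phi\in r^{-3}\Cs^{s''-1}(D)$, then
\[
\textstyle\phi\;\in\;\sum_{j\in\Z\cap[s,s']}\phi_j\;+\;r^{-1}\Cs^{s'-1}(D)
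\]
where $\phi_j$ is a homogeneous solution of order $j$ that is regular at $\scri^+$ and $\scri^-$.
\end{lemma}
\begin{proof}
We invert $N(\sigma)$ on $C^\infty([-1,1]\times S^2)$ for $\re\sigma>1$ and $\sigma\notin\Z$.
Fix a mode $\ell$. The Wronskian of the solutions \eqref{eq:twosol} is
$2(\sigma-1)J(-1)(1-\tau^2)^{\sigma-2}$, which is nonzero. The first solution is non-smooth
exactly at $\tau=1$, and the second exactly at $\tau=-1$. Hence $N(\sigma)$ is injective.
Variation of constants gives
\begin{align*}
(N(\sigma)^{-1}F)(\tau)&=-\frac{(KF)(\tau)+(K\check F)(-\tau)}{2(\sigma-1)J(-1)}\\
(KF)(\tau)&=(1+\tau)J(-\tau)\int_0^1v^{1-\sigma}\,(JF)\big({-1}+(1+\tau)v\big)\,dv
\end{align*}
where $\check F(\tau)=F(-\tau)$. The integral converges for $\re\sigma<2$. Integration by parts
continues it meromorphically, with values in $C^\infty[-1,1]$ and simple poles at integers.

Let $\re\sigma$ be in a compact subset of $(1,\infty)$, let $\sigma$ have distance at least
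$\eps$ from $\Z$, and fix an integer $n\ge2\re\sigma$. Then $|\sigma-2-(i+n)|\ge|\sigma+i|$ for
all $i\ge0$. Pairing factors in \eqref{eq:Jends} accordingly gives
\[
|J(-1)|^{-1}\le C(1+\ell+|\sigma|)^{n}
\]
Hence each $C^i$-norm of $N(\sigma)^{-1}F$ is bounded by a $C^{i'}$-norm of $F$ times a
polynomial in $\ell$ and $|\sigma|$, and we can sum over $\ell$. In each mode the poles are at
most double. So by the maximum principle, $N(\sigma)^{-1}$ is a meromorphic family on
$C^\infty([-1,1]\times S^2)$ with poles only at integers. It grows polynomially in vertical strips.

Cut $\phi$ off to small $\varrho$, and let $\psi(\sigma)$ and $F(\sigma)$ be the integrals of
$r\phi$ and $r^3\Box\phi$ against $\varrho^{-\sigma}d\varrho$. They are holomorphic for
$\re\sigma<s$ respectively $\re\sigma<s''$, take values in $C^\infty([-1,1]\times S^2)$, and
decay rapidly on vertical lines. By \eqref{eq:N} we have $\psi=N^{-1}F$, which continues $\psi$
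to $\re\sigma<s''$. In the inverse Mellin transform, shift the contour to $\re\sigma=s'$. The
new integral is in $r^{-1}\Cs^{s'-1}(D)$. The residue at $j$ has order $j$ and is regular at
$\scri^\pm$. It solves the wave equation because $F$ has no pole. It is homogeneous by
Lemma \ref{lem:regular}.
\end{proof}

\subsection{Linearized gravity}\label{sec:lingrav}

For a symmetric two-tensor $h$ let $\Rm(h)$ be the linearized Riemann tensor about $\eta$. It
vanishes if $h=\Lie_\xi\eta$. The tensor $\Box\Rm(h)$ is a combination of second derivatives of
the linearized Ricci tensor. We call $h$ a \emph{linear solution} if the linearized Ricci tensor
vanishes. A direct calculation gives the homotopy formula that underlies the radial gauge,
\begin{equation}\label{eq:homotopy}
Z(Z+1)h_{\mu\nu}+2y^\alpha y^\beta\Rm(h)_{\mu\alpha\nu\beta}=\p_\mu\Xi_\nu+\p_\nu\Xi_\mu
\end{equation}
where $\Xi_\nu=Z(y^\mu h_{\mu\nu})-\frac12\p_\nu(y^\alpha y^\beta h_{\alpha\beta})$. If $h$ has
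order $j\ge2$, or lies in $\Cs^a$ with $a>1$, then with $\xi=(Z(Z-1))^{-1}\Xi$ this becomes
\begin{equation}\label{eq:radial}
h_{\mu\nu}=-2\big(Z(Z+1)\big)^{-1}\big(y^\alpha y^\beta\Rm(h)_{\mu\alpha\nu\beta}\big)
+(\Lie_\xi\eta)_{\mu\nu}
\end{equation}

The curvature of a real linear solution is given by the complex Newman-Penrose components
$\Psi_0,\dots,\Psi_4$, of spin weights $2,\dots,-2$, see \cite{NP}. Set $\p_\pm=\p_r\pm\p_t$ in
coordinates $(t,r)$. In a suitable normalization the Bianchi equations are
\begin{subequations}\label{eq:bianchi}
\begin{align}
\p_+(r^{5-i}\Psi_i)&=r^{4-i}\,\bar\eth\Psi_{i-1}&&i=1\dots4\label{eq:bianchi+}\\
\p_-(r^{i+1}\Psi_i)&=-r^{i}\,\eth\Psi_{i+1}&&i=0\dots3\label{eq:bianchi-}
\end{align}
\end{subequations}
Here $\bar\eth\eth=\Delta_{S^2}$ on functions and $[\bar\eth,\eth]=2s$ on spin weight $s$. On spin
weight $s>0$ the operator $\bar\eth$ is injective, and its image consists of the modes $\ell\ge s$.
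The conjugate statement holds for $\eth$. We set $\phi(h)=r^2\Psi_2$.

\begin{lemma}\label{lem:psi2}
Let $h$ be a real linear solution of order $j\ge2$, either on $D$ or as a series \eqref{eq:series}.
Then $\phi(h)$ solves the wave equation and determines $\Rm(h)$. Its modes $\ell\le1$ vanish, except
for a term $r^{-2}A(\omega)$ in mode $\ell=1$ when $j=2$. Conversely, every solution of the wave
equation on $D$ of order $j$ with this property is $\phi(h)$ for such an $h$.
\end{lemma}
\begin{proof}
The wave equation follows from \eqref{eq:bianchi+} with $i=2$ and \eqref{eq:bianchi-} with $i=1$.
The equations \eqref{eq:bianchi+} with $i=2,1$ and \eqref{eq:bianchi-} with $i=2,3$ determine the
other components from $\Psi_2$. In mode $0$ they give $\p_\pm(r^3\Psi_2)=0$, so $\Psi_2=0$. In mode
$1$ they give $\p_\pm^2(r^4\Psi_2)=0$, so $r^4\Psi_2$ is a polynomial in $(t,r)$ of degree $2-j$.

Conversely, define the other components by these four equations. The remaining four follow by
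applying $\bar\eth$ respectively $\eth$, and using the wave equation and the commutator. We obtain a
Weyl tensor $W$ that satisfies the Bianchi identity, so it is locally in the image of $\Rm$. Applying
$\Rm$ to \eqref{eq:homotopy} shows that $-2y^\alpha y^\beta W_{\mu\alpha\nu\beta}$ has curvature
$(Z+2)(Z+3)W$. Now apply $(Z(Z+1))^{-1}$ to this tensor.
\end{proof}

For later use, if $\phi(h)$ starts with $r^{-1}\phi_1$ at $\scri^+$ then by \eqref{eq:bianchi-},
\begin{equation}\label{eq:psi4}
\eth^2\Psi_4=4r^{-1}\p_u^2\phi_1+\text{higher powers of $1/r$}
\end{equation}

We say that $w$ is in \emph{linear Bondi gauge} if $w_{rr}=w_{rA}=\sg^{AB}w_{AB}=0$ in coordinates
$(u,r,\omega)$, and if the expansions of its Cartesian components at $\scri^+$ contain only powers
$r^{-n}$ with $n\ge1$.

\begin{lemma}\label{lem:nogauge}
Let $w$ be in linear Bondi gauge.
\begin{enumerate}[label=(\alph*)]
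\item\label{item:ng1} Suppose $w$ has order $j\ge2$, as a polyhomogeneous tensor on $D$ or as a series
\eqref{eq:series}. If $\Rm(w)=0$ then $w=0$.
\item\label{item:ng2} Suppose $w\in z\Cs^a$ and $1<a<a'$. If $\Rm(w)\in\Cs^{a'+2}$ then $w\in z\Cs^{a'}$.
\end{enumerate}
\end{lemma}
\begin{proof}
In case \ref{item:ng1} let $\equiv$ denote equality. In case \ref{item:ng2} each quantity below lies in
some $z^{-n}\Cs^{a+i}$, with an integer $i$ given by scaling, and $\equiv$ denotes equality modulo
$\bigcup_nz^{-n}\Cs^{a'+i}$. By \eqref{eq:radial} we have $w\equiv\Lie_\xi\eta$. The three gauge
conditions give
\[
\p_r\xi^u\equiv0\qquad r^2\p_r\xi^A\equiv\nabla^A\xi^u\qquad \xi^r\equiv-\tfrac r2\nabla_A\xi^A
\]
where $\nabla$ is the connection of $\sg$. Hence $\xi^u\equiv\alpha$ and
$\xi^A\equiv\kappa^A-r^{-1}\nabla^A\alpha$, where $\alpha(u,\omega)$ and $\kappa(u,\omega)$ are the
coefficients of $r^0$. Both decay as $u\to-\infty$. The coefficient of $r^2$ in $w_{uA}$ vanishes, which
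gives $\p_u\kappa\equiv0$ and so $\kappa\equiv0$. The coefficient of $r^0$ in $w_{ur}$ vanishes, which now
gives $\p_u\alpha\equiv0$ and so $\alpha\equiv0$. Thus $w\equiv0$.
\end{proof}

\section{Neighborhood of null infinity}

In this section we work at $\scri^+$. All statements have analogues at $\scri^-$.

\subsection{Bondi coordinates}

The next lemma collects what we use from \cite{HV,MOT}. In this lemma and in the construction of Bondi
coordinates, the spaces of Section \ref{sec:spaces} are defined using the Schwarzschild retarded time
$u=t-r-2m\log(r-2m)$. Statements that involve $\eps$ hold for all $\eps>0$.

\begin{lemma}\label{lem:HV}
Let $d$ be admissible. After a change on a bounded set, $d$ is vacuum data on $\R^3$ whose maximal
development $(\R^4,g)$ is causally geodesically complete. There are $1<a<2$ and $0<b<1$, and coordinates
with initial surface $t=0$, such that $h=g-g_m$ satisfies
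\[
h\in\A^{a,1-\eps}\qquad\qquad h(\p_r,\p_r)\in\A^{a,1+b}
\]
where $\p_r$ is taken at fixed $u$. If $d$ is polyhomogeneous then so is $h$. The same bounds and expansions
in $1/r$ hold for $u$ in any compact interval. The time reflected statements hold in the same coordinates.
\end{lemma}
\begin{proof}
Suppose first that $d$ is defined on $\R^3$, and that $m$ and a certain weighted Sobolev norm of finite order
of $d$ are small. Then this is \cite[Theorem 1.1]{HV}, in the precise forms given in Sections 6 and 7 there.
The index sets given there have integer exponents if those of the data do.

In general, rescale $d$ to $(\gamma(Rx),Rk(Rx))$ with $R$ large. We may take $a<2$ in \eqref{eq:admissible}.
On a fixed annulus, the rescaled data are $O(R^{-1})$-close to flat data, their energy $E$ is comparable to
$m/R$, and their other nine charges are $O(R^{-a})$. By \cite[Theorem 1.7, Remark 1.9]{MOT}, smooth data on an
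annulus can be glued to a flat interior if $E>0$ is small, and if the other charges and the squared
$H^s\times H^{s-1}$ distance to flat data are small multiples of $E$. Here $s>\frac32$ is any fixed number, and
the glued data are smooth and $O(E^{1/2})$-close to flat. Hence the first case applies. Now scale back.
\end{proof}

\begin{lemma}\label{lem:bondi}
There are coordinates $(u',r',\omega')$ with
\[
\log(u'/u)\in\A^{a,b}\qquad\qquad \log(r'/r),\ \omega'-\omega\in\A^{a,1-\eps}
\]
in which, dropping the primes, $g$ is given by
\begin{equation}\label{eq:bondi}
g_+=-(f+V)e^{2\beta}du^2-2e^{2\beta}du\,dr+q_{AB}(r\,d\omega^A-U^Adu)(r\,d\omega^B-U^Bdu)
\end{equation}
Here $\det q=\det\sg$ and
\begin{equation}\label{eq:bondibounds}
q-\sg\in\A^{a,1-\eps}\qquad\beta\in\A^{a,b}\qquad U,V\in\A^{a,-\eps}
\end{equation}
If $d$ is polyhomogeneous then so are the coordinate change and $g_+$. The coordinates extend to all $u\in\R$
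for sufficiently large $r$, with the same behavior in $1/r$.
\end{lemma}
\begin{proof}
Let $\tilde h=g^{-1}-g_m^{-1}$. Then $\tilde h\in\A^{a,1-\eps}$ and $\tilde h(du,du)\in\A^{a,1+b}$. Write
$u'=ue^\chi$ and $p=(p_0,p_A)=(u\p_u\chi,\p_A\chi)$. Then
\[
\nu=e^{-\chi}du'=(1+p_0)\,du-z\,(\theta\chi\,dr+p_A\,r\,d\omega^A)
\]
The eikonal equation, divided by $z$, reads
\[
2(1+p_0)\,\theta\chi+z\big(f(\theta\chi)^2+\sg^{AB}p_Ap_B\big)+z^{-1}\tilde h(\nu,\nu)=0
\]
For small $p$ and $\rho$ we solve it as $\theta\chi=H(u,r,\omega,p)$. The function $H$ is $O(z^b)$, together with
all derivatives along $\rho\p_\rho$, $z\p_z$, $\p_p$ and rotations. At $p=0$, both $H$ and $\p_pH$ are in $\A^{a,b}$.

This is a Hamilton-Jacobi equation with time $\log r$ and position $(\log|u|,\omega)$, and $z^b$ is integrable in
time. By Picard iteration and Gronwall's inequality, for each limiting position there is a unique characteristic
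with $p\to0$ as $r\to\infty$. It differs from a constant by $O(\rho^az^b)$, together with all derivatives with
respect to time and the limiting position. Hence the characteristics form a foliation and define a solution
$\chi\in\A^{a,b}$. They are null geodesics along which $u'$ is constant. Let $\omega'$ be the limit of $\omega$ along
them. Since $\p H/\p p_A$ is in $\A^{a,1-\eps}$ along the solution, so is $\omega'-\omega$. Therefore
\begin{equation}\label{eq:differential}
r\,d\omega'-r\,d\omega\;\in\;\A^{a,-\eps}du+\A^{a,1-\eps}dr+\A^{a,1-\eps}r\,d\omega
\end{equation}
Define $r'$ and $q$ by $g^{-1}(d\omega'^A,d\omega'^B)=r'^{-2}q^{AB}$ and $\det q=\det\sg$. By
\eqref{eq:differential}, both $\log(r'/r)$ and $q-\sg$ are in $\A^{a,1-\eps}$. Then $dr'-dr$ is also in the right
hand side of \eqref{eq:differential}. Pairing $dr'$ with $du'$, $d\omega'$, $dr'$ gives the bounds for $\beta,U,V$.

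Let $h$ be polyhomogeneous. Set $\chi_0=0$ and $\chi_{n+1}=-\int_r^\infty H(p[\chi_n])\frac{dr}{r}$, where $p[\chi_n]$
is $p$ computed from $\chi_n$. These functions are polyhomogeneous. Since $\p_pH\in\A^{a,b}$ whenever $p\in\A^{a,b}$,
induction gives $\chi-\chi_n\in\A^{(n+1)a,(n+1)b}$. Hence $\chi$ is polyhomogeneous. The same iteration applies to the
transport equation for $\omega'$. In the variables $(\log\rho,\log z,\omega)$ the coordinate change differs from the
identity by $\A^{a,b}$. So by Taylor's theorem, it and its inverse preserve polyhomogeneity. For $u$ in a compact interval
the argument is the same, with small $1/r$ in place of small $\rho$.
\end{proof}

From now on $(u,r,\omega)$ are these Bondi coordinates. We view $g_+$ as a metric on the far part of $D$ by setting
$t=u+r$. Then Schwarzschild is $\bar g_m=\eta+\frac{2m}{r}du^2$. Similarly we obtain $g_-$ from the Bondi coordinates
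at $\scri^-$. For polyhomogeneous data,
\begin{equation}\label{eq:bondiseries}
\textstyle g_+\sim\bar g_m+\sum_{j\ge2}g_{+,j}
\end{equation}
with $g_{+,j}$ of order $j$, and analogously for $g_-$.

We recall the Bondi-Sachs equations, see \cite{MW}, where $U$ and $V$ are normalized differently. Let $D_A$ and
$\mathscr{R}$ be the connection and scalar curvature of $q$, and use $q$ to contract indices. Then
\begin{subequations}\label{eq:BS}
\begin{align}
\theta\beta&=\tfrac1{16}|\theta q|^2\label{eq:BSbeta}\\
(\theta+2)P_A&=2(\theta-2)D_A\beta-D^B\theta q_{AB}\label{eq:BSP}\\
(\theta-1)U^A&=e^{2\beta}P^A\label{eq:BSU}\\
2(\theta+1)V&=e^{2\beta}\big(\mathscr{R}-2D^AD_A\beta-2|D\beta|^2-\tfrac12|P|^2\big)-2+D_A(\theta+3)U^A\label{eq:BSV}\\
(\theta+1)\p_uq&=r^{-1}E+\tfrac12\jap{\theta q,\p_uq}\,q\label{eq:BSq}
\end{align}
\end{subequations}
Equation \eqref{eq:BSU} defines $P$. The tensor $E$ is the trace-free part of
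\begin{equation}\label{eq:E}
\tfrac12(\theta+1)(f\theta q_{AB})+2D_AD_B\beta-(\theta+1)D_{(A}U_{B)}+\text{nonlinear terms}
\end{equation}
The nonlinear terms are smooth functions, vanishing to second order, of $q-\sg$, $\beta$, $U$, $V$ and their derivatives
along $\theta$ and $S^2$.

\subsection{Smoothness in Bondi coordinates}

The function $u$ does not decrease along future causal curves, and its level sets are ruled by null geodesics. Hence, to
the future of the initial surface, $\{u\le u_1\}$ is the domain of dependence of its intersection with that surface.
Definition \ref{def:smooth} therefore asks that, for some $u_1$,
\begin{equation}\label{eq:endpoints}
\text{every future inextendible null geodesic in $\{u\le u_1\}$ ends on $\scri^+$}
\end{equation}
The same holds for a slice that differs from the initial surface by a symbol of negative order. So
Definition \ref{def:smooth} is invariant under such a change of slice.

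\begin{lemma}\label{lem:criterion}
Admissible data have smooth future null infinity if and only if $q,\beta,U,V$ are smooth functions of $(u,1/r,\omega)$ up
to $1/r=0$, for all sufficiently negative $u$.
\end{lemma}
\begin{proof}
With $s=1/r$ one has
\begin{equation}\label{eq:conformal}
s^2g_+=2e^{2\beta}du\,ds-s^2(f+V)e^{2\beta}du^2+q(d\omega-sU du,d\omega-sU du)
\end{equation}
If the functions are smooth, then this is a smooth Lorentzian metric up to $s=0$, and $u-s$ has timelike gradient. The future
end of a geodesic in \eqref{eq:endpoints} stays in a compact subset of the extension, because $u$ is monotone. Hence it has finite
Riemannian length. Its endpoint must lie on $s=0$.

Conversely, let an extension be given. By the vacuum equations $\scri^+$ is null, so a null geodesic that is tangent to $\scri^+$
stays in it. Hence each curve of constant $u<u_1$ and $\omega$ meets $\scri^+$ transversally. By smooth dependence on initial
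conditions, the nearby curves, parametrized by $\Omega$, define a map of $(u,\Omega,\omega)$ that is smooth up to $\Omega=0$.
Thus $\Omega^2g$ is smooth in these variables. Its restriction to constant $u$ is $(\Omega r)^2q$. Taking determinants,
$(\Omega r)^4$ is smooth.

An affine parameter for $g$ has differential $e^{2\beta}dr$, and one for $\Omega^2g$ has differential $\Omega^2e^{2\beta}dr$.
Since $\beta\to0$, transversality implies that $\Omega r$ has a positive limit. Hence $s/\Omega$ is smooth and positive, and
\eqref{eq:conformal} is smooth in $(u,s,\omega)$. So $q,\beta,sU,s^2V$ are smooth. By \eqref{eq:bondibounds}, $U$ and $V$ have
no poles.
\end{proof}

The next lemma rests on the conservation of leading logarithmic coefficients along $\scri^+$, observed in \cite{CMS}.

\begin{lemma}\label{lem:conservation}
Let $d$ be polyhomogeneous.
\begin{enumerate}[label=(\alph*)]
\item\label{item:c1} The expansion of $g_+-\bar g_m$ at $\scri^+$ starts at the power $r^{-1}$, whose coefficient does not
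depend on $\lambda$.
\item\label{item:c2} If all $g_{+,j}$ are regular at $\scri^+$, then $q,\beta,U,V$ are smooth up to $1/r=0$ for all $u\in\R$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $q_n,\beta_n,P_n,U_n,V_n$ be the coefficients of $r^{-n}$, which are polynomials in $\lambda$. The operator $\theta$ acts on
them as $-n-\p_\lambda$. By \eqref{eq:bondibounds} and \eqref{eq:BS}, $q_0=\sg$ and the other coefficients of index zero vanish.

By \eqref{eq:BSq} we have $\p_u\p_\lambda q_1=0$. Since $q_1\to0$ as $u\to-\infty$, we get $\p_\lambda q_1=0$. The other equations
give $\beta_1=0$ and $U_1=-\frac12\dv q_1$ and
\[
-2\p_\lambda V_1=\dv\dv q_1+2\dv U_1=0
\]
This proves \ref{item:c1}.

In \ref{item:c2}, the $\lambda$-derivative of each coefficient tends to zero as $u\to-\infty$. So it vanishes if it is independent
of $u$. Let $n\ge2$, and assume that the coefficients of lower index do not depend on $\lambda$. By \eqref{eq:BSq} neither does
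$(n-1+\p_\lambda)\p_uq_n$. Hence $\p_u\p_\lambda q_n=0$, and so $\p_\lambda q_n=0$. The equations
\eqref{eq:BSbeta}--\eqref{eq:BSV} now show successively that $\beta_n,P_n,U_n,V_n$ do not depend on $\lambda$, provided we check
the one resonant coefficient $P_2$.

Let $\hat q_2$ be the $\sg$-trace-free part of $q_2$. The determinant condition gives
$q^{-1}\theta q=-r^{-1}q_1-2r^{-2}\hat q_2+\dots$, so the $r^{-2}$ coefficient of $D^B\theta q_{AB}$ is
$-2\dv\hat q_2+\frac14\nabla|q_1|^2$. Since $\beta_2=-\frac1{32}|q_1|^2$, equation \eqref{eq:BSP} gives
$\p_\lambda P_2=-2\dv\hat q_2$. The $r^{-1}$ coefficient of \eqref{eq:E} vanishes, so \eqref{eq:BSq} gives $\p_u\hat q_2=0$. Hence
$\p_\lambda P_2$ is independent of $u$, and vanishes.
\end{proof}

\subsection{Uniformity towards spacelike infinity}\label{sec:uniform}

\begin{lemma}\label{lem:uniform}
If admissible data have smooth future null infinity, then $g_+-\bar g_m\in z\Cs^a$, with $a$ as in Lemma \ref{lem:HV}.
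\end{lemma}
\begin{proof}
We work on $\{u\le u_0,\ z\le c\}$, with $u_0$ so negative that Lemma \ref{lem:criterion} applies. For $e>0$ with
$e\notin\Z\cup\{a\}$ set $\mathcal{T}^e=\Cs^a+\A^{a,e}$. This space is preserved by $\theta$, by $u\p_u$, by rotations, and by smooth
functions that vanish at zero. Its elements are of the form
\begin{equation}\label{eq:taylor}
\textstyle\sum_{0\le n<e}r^{-n}F_n(u,\omega)+\A^{a,e}
\end{equation}
with $F_n$ a symbol of order $n-a$ in $u$. Let $F\in\A^{a,-1}$ be smooth up to $1/r=0$, with no uniformity assumed. We claim that
for each $i\in\Z$,
\begin{subequations}
\begin{align}
(\theta+i)F\in\mathcal{T}^e\quad&\Rightarrow\quad F\in\mathcal{T}^e\label{eq:intr}\\
u\p_uF\in\mathcal{T}^e\quad&\Rightarrow\quad F\in\mathcal{T}^e\label{eq:intu}
\end{align}
\end{subequations}

For \eqref{eq:intr}, integrate in $z$ starting at $z=c$. This gives $F\in\mathcal{T}^e$ up to a multiple of $z^i$ if $i<0$, or of
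$z^i\log z$ if $0\le i<e$. Smoothness excludes both.

For \eqref{eq:intu}, write $u\p_uF$ as in \eqref{eq:taylor}. Since $a\notin\Z$, each $F_n$ is $u\p_u$ of a symbol of the same order.
After subtracting these terms we can assume that $u\p_uF=O(|u|^{e-a}r^{-e})$, with all derivatives. Integrating at fixed $r$ from
$u=-cr$, where $F=O(r^{-a})$, gives $F\in\A^{a,\min\{a,e\}}$. This settles the case $e<a$. If $e>a$, then $F|_{u=u_0}$ is $O(r^{-a})$
and smooth in $1/r$. Hence it is $r^{-2}$ times a smooth function of $(1/r,\omega)$, and so it lies in $\Cs^a$. Integrating from $u_0$
gives $F-F|_{u=u_0}\in\A^{a,e}$.

By \eqref{eq:bondibounds} we have $q-\sg\in\mathcal{T}^{3/4}$. Suppose $q-\sg\in\mathcal{T}^e$ with $e\ge\frac34$. Apply
\eqref{eq:intr} to \eqref{eq:BSbeta}--\eqref{eq:BSV} in turn. This gives $\beta,P,U,V\in\mathcal{T}^e$, and so $E\in\mathcal{T}^e$.
By \eqref{eq:BSq},
\[
u\p_u(\theta+1)(q-\sg)=-zE+\tfrac12\jap{\theta q,u\p_uq}\,q
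\]
Both $\theta q$ and $u\p_uq$ are in $z\Cs^a+\A^{a,e}$. Hence the right hand side is in $\mathcal{T}^{e'}$ for every allowed
$e'\le e+\frac34$. By \eqref{eq:intu} and \eqref{eq:intr}, so is $q-\sg$. Iterating, $q-\sg,\beta,U,V$ are in $\Cs^a$. They vanish at
$z=0$ by \eqref{eq:bondibounds} and \eqref{eq:BS}.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}

\subsection{Construction of the data}\label{sec:construction}

By \emph{formal data} we mean a formal solution of the constraints
\begin{equation}\label{eq:formaldata}
\textstyle(\gamma_m,0)+\sum_{j\ge2}(\gamma_j,k_j)
\end{equation}
where $\gamma_j$ and $rk_j$ have order $j$. By Lemma \ref{lem:constraints} in the appendix, this is the expansion of polyhomogeneous
data, and so it gives terms $g_{\pm,j}$ as in \eqref{eq:bondiseries}. The next lemma shows in particular that these terms do not depend
on any choices.

\begin{lemma}\label{lem:response}
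Suppose the expansions of two polyhomogeneous data sets agree below order $j$, and differ at order $j$ by the initial data of a linear
solution $h$ of order $j$ on $D$. Then $g_{\pm,i}=g'_{\pm,i}$ for $i<j$, and $g_{\pm,j}-g'_{\pm,j}$ is a linear solution with curvature
$\Rm(h)$.
\end{lemma}
\begin{proof}
We consider $g_+$. In Bondi coordinates the initial surface is
\[
x\mapsto(-2m\log(r-2m),x)+\xi(x)
\]
where $\xi/r$ has an expansion in terms of orders at least two. Set $w=g_+-g'_+$ and $\zeta=\xi-\xi'$. Let $i\le j$, and assume that $w$
and $\zeta/r$ have no terms of order less than $i$. Denote their terms of order $i$ by $w_i$ and $\zeta_i/r$. Then $w_i$ is a linear solution,
and it is in linear Bondi gauge by Lemma \ref{lem:conservation}\ref{item:c1}. The two data sets differ at order $i$ by the linearized data
of $w_i+\Lie_{\zeta_i}\eta$ on $t=0$.

Linearized data determine the curvature on $t=0$ by the Gauss-Codazzi equations, and hence on $D$ by the Bianchi equations. For $i=j$ this
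gives $\Rm(w_j)=\Rm(h)$. For $i<j$ it gives $\Rm(w_i)=0$, so $w_i=0$ by Lemma \ref{lem:nogauge}\ref{item:ng1}. Then $\zeta_i$ is the
restriction of a Killing field of $\eta$. It decays, so it vanishes. Now use induction on $i$.
\end{proof}

\begin{lemma}\label{lem:construction}
For every $\mom\in\Mom$ there are formal data for which all $g_{+,j}$ are regular at $\scri^+$, all $g_{-,j}$ are regular at $\scri^-$,
and the moments are $\mom$.
\end{lemma}
\begin{proof}
Suppose this holds below order $j\ge2$. For $j=2$ we start with $(\gamma_m,0)$. We will only change terms of order at least $j$, so the
process converges as a formal series. Let $\phi$ be a wave of order $j$ as in Lemma \ref{lem:psi2}, say $\phi=\phi(h)$. By \emph{adding $\phi$}
we mean adding the initial data of $h$ to $(\gamma_j,k_j)$, and then correcting the higher terms by Lemma \ref{lem:constraints}. By
Lemma \ref{lem:response}, this changes $g_{\pm,j}$ by a linear solution $w_\pm$ with $\phi(w_\pm)=\phi$, and it leaves the lower terms unchanged.

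Consider the series $\delta_+=\p_\lambda g_{+,j}$ at $\scri^+$. Apply $\p_\lambda$ to the Einstein equations and to the gauge conditions. Since
the lower terms are regular, $\delta_+$ is a linear solution in linear Bondi gauge. By Lemmas \ref{lem:psi2} and \ref{lem:nogauge}\ref{item:ng1},
\begin{equation}\label{eq:defect}
\text{$g_{+,j}$ is regular at $\scri^+$}\quad\Leftrightarrow\quad\phi(\delta_+)=0
\end{equation}
Adding $\phi$ changes $\phi(\delta_+)$ by $\p_\lambda\phi$. Define $\delta_-$ at $\scri^-$ in the same way.

By Lemma \ref{lem:conservation}\ref{item:c1}, the series $\delta_+$ and hence its curvature contain only powers $r^{-n}$ with $n\ge2$. As in the
proof of Lemma \ref{lem:incoming}, a nonzero $\phi(\delta_+)$ starts with $r^{-1}$ or with $r^{-j}$. The first case is excluded by
\eqref{eq:psi4}, because $\p_u^2$ is injective on $|u|^{1-j}$ times polynomials in the logarithms. Hence by Lemma \ref{lem:incoming},
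\[
\phi(\delta_+)=I_j[c]
\]
for a polynomial $c(\omega,\lambda)$. It has only modes $\ell\ge2$. For $j\ge3$ this is Lemma \ref{lem:psi2}. For $j=2$ use that $g_{+,2}$ is
itself a linear solution, so that the modes $\ell\le1$ of $\phi(g_{+,2})$ do not depend on $\lambda$.

Add $-I_j[\int_0^\lambda c]$. By Lemma \ref{lem:incoming} this makes $\phi(\delta_+)$ zero. This wave is regular at $\scri^-$, so it does not
change $\phi(\delta_-)$. The time reflected step makes $\phi(\delta_-)$ zero and does not change $\phi(\delta_+)$. By \eqref{eq:defect}, both
$g_{\pm,j}$ are now regular.

Finally add $\phi_j[A,B]$ from Lemma \ref{lem:regular}, with $(A,B)\in\Mom_j$. This preserves regularity. It changes the term of order $j$ in
$r^2\Psi_2$ by $\phi_j[A,B]$, and so it changes the $j$th moment by $(A,B)$. Hence we can make this moment equal to $\mom_j$.
\end{proof}

\begin{remark}
Suppose that at one order we also add the time reflection of $I_j[\lambda c_1]$, with $c_1\neq0$ in modes $\ell\ge2$, and that from then on we
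omit the corrections at $\scri^-$. By Lemmas \ref{lem:criterion} and \ref{lem:conservation}, the resulting data have smooth future null infinity
but not smooth past null infinity.
\end{remark}

\subsection{Comparison of two smooth solutions}\label{sec:comparison}

\begin{lemma}\label{lem:transition}
Consider metrics $g_1,g_1',g_2,g_2'\in\eta+S^{-1}$ on $D$, and maps $\Phi,\Phi'\in\mathrm{id}+S^{1/8}$ whose difference is a symbol of negative
order. Assume $\Phi^*g_1=g_2$ and $\Phi'^*g_1'=g_2'$ modulo $S^{-\infty}$. If $w_i=g_i-g_i'\in S^{-a}$ for $i=1,2$ with $a>1$, then
\[
\Rm(w_1)-\Rm(w_2)\in S^{-a-2-7/8}
\]
\end{lemma}
\begin{proof}
Suppose $\zeta=\Phi-\Phi'\in S^{1-e}$ with $1<e\le a$. By Taylor's theorem,
\begin{equation}\label{eq:transition}
w_2-w_1-\Lie_\zeta\eta\in S^{-e-7/8}
\end{equation}
So $\Lie_\zeta\eta\in S^{-e'}$ with $e'=\min\{a,e+\frac78\}$. The second derivatives of $\zeta$ are linear combinations of first derivatives of
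$\Lie_\zeta\eta$. Integrating twice along rays from infinity gives $\zeta\in S^{1-e'}$. After finitely many steps we can take $e=a$. Now apply
$\Rm$ to \eqref{eq:transition}.
\end{proof}

\begin{lemma}\label{lem:comparison}
Let $d,d'$ be admissible data with smooth null infinity, and set $w_\pm=g_\pm-g_\pm'$. Then one of the following holds:
\begin{itemize}
\item $w_\pm\in\Cs^a$ for all $a$. We say that $d,d'$ agree to all orders.
\item There are an integer $j\ge2$, a number $a'>j$ and a nonzero $(A,B)\in\Mom_j$ such that $w_\pm\in w_{\pm,j}+\Cs^{a'}$, where the $w_{\pm,j}$
are homogeneous linear solutions with $\phi(w_{\pm,j})=\phi_j[A,B]$. We say that $d,d'$ first differ at order $j$, by $(A,B)$.
\end{itemize}
\end{lemma}
\begin{proof}
Let $a_*$ be the supremum of all $a$ for which both $w_\pm$ are in $\Cs^a$. By Lemma \ref{lem:uniform} we have $a_*>1$. Assume that $a_*$ is finite.
Choose $a>1$ and $a'\notin\Z$ with
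\[
a_*-\tfrac18<a<a_*<a'<a_*+\tfrac12
\]
We have $w_+\in z\Cs^a$, and $g_+,g_+'\in\eta+z\Cs^1$. Subtracting the Einstein equations shows that the linearized Ricci tensor of $w_+$ is in
$\Cs^{a+3}$. Hence
\[
\Rm(w_+)\in r^{-1}\Cs^{a+1}\qquad\qquad\Box\Rm(w_+)\in r^{-3}\Cs^{a+2}
\]
For the second statement we used that $\Box\Rm(w_+)$ is in $\Cs^{a+5}$, and that it vanishes to third order at $z=0$ by \eqref{eq:N}. The same holds
for $w_-$.

By Lemma \ref{lem:bondi}, for both data sets the map from past to future Bondi coordinates is $(t,x)\mapsto(t-4m\log(r-2m),x)$, up to a symbol of
negative order. Hence $\Rm(w_+)-\Rm(w_-)\in S^{-a-2-7/8}$ by Lemma \ref{lem:transition}. Let $\varphi(\tau)$ be a cutoff that is $1$ near $\tau=1$ and
$0$ near $\tau=-1$, and set
\[
W=\varphi\Rm(w_+)+(1-\varphi)\Rm(w_-)
\]
Then $W\in r^{-1}\Cs^{a+1}(D)$ and $\Box W\in r^{-3}\Cs^{a+1+7/8}(D)$. Apply Lemma \ref{lem:mellin} to the components of $W$, with $s=a+2$ and $s'=a'+2$.
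The interval $[a,a']$ contains at most one integer $j$. We obtain
\[
\Rm(w_\pm)\in W_j+\Cs^{a'+2}
\]
where $W_j$ is homogeneous of order $j+2$ and regular at both $\scri^+$ and $\scri^-$. If there is no such integer then this term is absent.

By the determinant condition, the angular trace of $w_\pm$ is in $\Cs^{a+1}$. After subtracting it, $w_\pm$ is in linear Bondi gauge. If $W_j$ were absent
or zero, Lemma \ref{lem:nogauge}\ref{item:ng2} would give $w_\pm\in\Cs^{a'}$, contrary to $a'>a_*$. So $W_j\neq0$. The same lemma applies to $(Z+j)w_\pm$,
whose curvature is $(Z+j+2)\Rm(w_\pm)$. It gives $(Z+j)w_\pm\in\Cs^{a'}$. Hence $w_\pm\in w_{\pm,j}+\Cs^{a'}$ with $w_{\pm,j}$ homogeneous of order $j$.

Both $w_{\pm,j}$ have curvature $W_j$, and they are linear solutions because $j<a+1$. Thus $\phi(w_{+,j})=\phi(w_{-,j})$ is a wave that is regular at
$\scri^+$ and $\scri^-$. By Lemmas \ref{lem:regular} and \ref{lem:psi2} it is $\phi_j[A,B]$ for a nonzero $(A,B)\in\Mom_j$.
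\end{proof}

\subsection{Conclusion of the proof}\label{sec:proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Take the formal data from Lemma \ref{lem:construction}, realize them by Lemma \ref{lem:constraints}, and extend them to $\R^3$ by Lemma \ref{lem:HV}. This
defines $d_{\mom}$.

\ref{item:existence}: By Lemma \ref{lem:conservation}\ref{item:c2}, the metric \eqref{eq:conformal} is smooth for all $u\in\R$, and likewise at $\scri^-$. So
the data have smooth null infinity by Lemma \ref{lem:criterion}. The expansion \eqref{eq:psi2exp} holds because $g_+$ is polyhomogeneous with regular terms.

\ref{item:classification}: Let $d$ have smooth null infinity. In the second case of Lemma \ref{lem:comparison}, the difference of the two functions
$r^2\Psi_2$ has leading term $\phi_j[A,B]$. Hence $d_{\mom}$ and $d_{\mom'}$ first differ at the first index $j$ with $\mom_j\neq\mom'_j$, and they differ there by
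$\mom_j-\mom_j'$.

Suppose $d$ and $d_{\mom}$ do not first differ at any order below $j$. For $j=2$ this holds for every $\mom$. If they first differ at order $j$ by $(A,B)$, add
$(A,B)$ to $\mom_j$ and call the result $\mom'$. Then $d$ and $d_{\mom'}$ both first differ from $d_{\mom}$ by $(A,B)$. So they do not first differ from each other
at any order up to $j$. Each entry of $\mom$ is changed at most once, and in the limit we obtain $\mom$ such that $d$ and $d_{\mom}$ agree to all orders. Let $\Phi$ be
the map that identifies their future Bondi coordinates. By Lemma \ref{lem:bondi} it satisfies \eqref{eq:equiv}.

Conversely, let $d$ be equivalent to $d_{\mom}$. In the development of $d$, the slice $\Phi(\{t=0\})$ carries data with the same expansion as $d_{\mom}$. By
Lemma \ref{lem:response} these data have the same terms $g_{\pm,j}$, which are regular. So they have smooth null infinity by Lemmas \ref{lem:conservation} and
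\ref{lem:criterion}. Then so does $d$, by the remark after \eqref{eq:endpoints}.

\ref{item:uniqueness}: Let $d$ be equivalent to $d'=d_{\mom}$. By \ref{item:classification}, Lemma \ref{lem:comparison} applies. Suppose that $d,d'$ first differ at
order $j$. Apply Lemma \ref{lem:transition} with $a=j$, with $g_1=g_+$ and $g_1'=g_+'$, and with $g_2=g_2'$ the development of $d_{\mom}$. It gives
$\Rm(w_{+,j})=0$, a contradiction. Hence $d$ and $d_{\mom}$ agree to all orders, and they have the same expansion \eqref{eq:psi2exp}.
\end{proof}

\begin{proof}[Proof of Corollaries \ref{cor:radiating} and \ref{cor:news}]
Lemma \ref{lem:comparison} also applies when $g'$ is the Schwarzschild metric in its standard coordinates, whose moments vanish. For a linear solution in linear
Bondi gauge, the $r^{-1}$ coefficient of $\Psi_4$ is a nonzero multiple of the complex component of $\p_u^2q_1$. So by \eqref{eq:psi4}, the tensor $w_{+,j}$ contributes
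a term $|u|^{1-j}C(\omega)$ to $q_1$, where $C=0$ if and only if $B=0$.

In Corollary \ref{cor:news} the expansion exists because the data agree to all orders with some $d_{\mom}$. Elements of $\Mom_2$ have $B=0$, so there is no
contribution from $j=2$. Hence $q_1=O(|u|^{-2+\eps})$, and the bound for $\p_uq_1$ follows.

For Corollary \ref{cor:radiating} take $d_{\mom}$ with $B_4\neq0$ and all other entries zero. It first differs from Schwarzschild at order $4$, which gives the formula
for the news. Suppose $T$ exists. In Bondi coordinates $T=\p_t+\zeta$ with $\zeta$ of negative order, and $\Lie_\zeta g_++\p_tw_{+,4}$ is a symbol of order less than $-5$.
As in Lemma \ref{lem:transition} we get $\zeta\in S^{-4}$, and then $\p_t\Rm(w_{+,4})=0$ on a cone. This is false, because $\phi_4[0,B_4]$ is a rational function of
$(t,r)$ that depends on $t$.
\end{proof}

\appendix
\section{Solutions of the constraints with prescribed expansion}\label{ap:constraints}

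Let $\mathcal{P}$ be the constraint map and $\mathcal{P}_0$ its linearization about the flat data $(\delta,0)$. Let $X^{\nu,s}=\jap{x}^{-\nu}H^s_b(\R^3)$, where $H_b^s$ is
the Sobolev space defined using the vector fields $\jap{x}\p_i$ and the Lebesgue measure. We use the following result of N\"utzi
\cite[Theorems 2 and 3, and the last remark of Appendix A]{N1}. There is a linear map $G$ with $\mathcal{P}_0G=1-\Pi$, where $\Pi$ maps to a finite-dimensional space of smooth
compactly supported functions. For all $s$ and all $\nu>\frac72$, the map $G$ and its commutators with $\jap{x}\p_i$ are bounded
\[
X^{\nu,s}\to X^{\nu-2,s+2}\oplus X^{\nu-1,s+1}
\]
where the two summands correspond to $\gamma$ and $k$. It is important here that one operator serves for all large $\nu$.

\begin{lemma}\label{lem:constraints}
If a finite sum \eqref{eq:formaldata} with terms up to order $j$ solves the constraints to that order, then it can be completed to formal data by higher terms. All formal data
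are the expansion of polyhomogeneous data on the complement of a ball.
\end{lemma}
\begin{proof}
At each further order $i$ one must solve $\mathcal{P}_0(\gamma_i,k_i)=F_i$, with $F_i$ of order $i+2$. With the ansatz
\[
\gamma_i=\alpha\delta\qquad\qquad k_i-(\tr k_i)\delta=\Lie_Y\delta-(\dv Y)\delta
\]
the left hand side is $(-2\Delta\alpha,\Delta Y)$. The flat Laplacian maps functions of order $i$ onto functions of order $i+2$, since logarithms are allowed. This proves the
first statement.

Let $d_0$ be a Borel sum of the formal data, so that $\mathcal{P}(d_0)$ decays rapidly. Rescale by a large factor $R$ as in Lemma \ref{lem:HV}, and cut off to flat data inside
the unit ball. As $R\to\infty$, the difference $d_0-(\delta,0)$ tends to zero in $S^{-1}\oplus S^{-2}$. Let $\varphi$ be a cutoff that vanishes for $r\le1$ and is $1$ for $r\ge2$.
Then $\varphi\mathcal{P}(d_0)$ tends to zero in the Schwartz space. Set $\mathcal{R}(v)=\mathcal{P}(d_0+v)-\mathcal{P}(d_0)-\mathcal{P}_0v$. For large $R$ the iteration
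\[
F^{(0)}=0\qquad\qquad F^{(n+1)}=-\varphi\mathcal{P}(d_0)-\mathcal{R}(GF^{(n)})
\]
is a contraction with constant $\frac12$ on a small ball in $X^{4,2}$, because $H_b^2$ is an algebra. Let $F$ be its limit.

Let $Q$ be a product of $i\ge1$ of the vector fields $\jap{x}\p_l$. Then $Q\mathcal{R}(GF^{(n)})$ is the derivative of $\mathcal{R}\circ G$ at $F^{(n)}$ applied to $QF^{(n)}$, plus
a remainder. By the commutator bounds, the remainder is bounded in $X^{4,2}$ in terms of the $X^{4,i+1}$-norm of $F^{(n)}$. By induction on $i$,
\[
\|QF^{(n+1)}\|_{X^{4,2}}\le\tfrac12\|QF^{(n)}\|_{X^{4,2}}+C_i
\]
with $C_i$ independent of $n$. Hence $F\in X^{4,s}$ for all $s$. The coefficients of $\mathcal{R}$ decay at least like $1/r$ relative to those of $\mathcal{P}_0$. So if
$F\in X^{\nu,s}$ for all $s$, the fixed point equation gives $F\in X^{\nu+1,s}$ for all $s$. Therefore $F$ and $GF$ are Schwartz. Finally,
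\[
\mathcal{P}(d_0+GF)=(1-\varphi)\mathcal{P}(d_0)-\Pi F
\]
has compact support. Now scale back.
\end{proof}

\end{document}
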